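\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathfrak R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\w}{\mathbf w}
\newcommand{\un}{\mathrm{un}}
\newcommand{\wtimes}{\widehat{\otimes}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\smatr}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
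\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Cyclic lattices and deformation rings]{On cyclic lattices and potentially semi-stable deformation rings of $\Gal(\overline{\Q}_p/\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic residual representation, we construct lattices with cyclic patched modules in all even weights and for all inertial types of even determinant, and we show that in odd weight they need not exist. This addresses a question of Hu and Pa\v{s}k\=unas. As applications we prove freeness over the Hecke algebra in all even weights, and we realise the universal deformation as the Tate module of the tower of non-split Cartan modular curves.
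\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge 5$ be a prime. Our coefficients are a finite extension $L/\Qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. Write $\epsilon$ for the cyclotomic character and $\omega$ for its reduction. Throughout, $\rho:G_{\Qp}\to\GL_2(k)$ is a continuous representation of one of the following two kinds:
\begin{equation}\label{G}\tag{\textbf G}
\rho\text{ is absolutely irreducible, or }\rho\sim\smatr{\delta_2}{*}{0}{\delta_1}\text{ is non-split and }\delta_1\delta_2^{-1}\neq 1,\omega^{\pm1}.
\end{equation}
Let $S$ be the ring representing the deformations of $\rho$ with a fixed determinant $\psi\epsilon$. Given Hodge--Tate weights $\w=(a,b)$, $a<b$, and an inertial type $\tau$, let $R$ be Kisin's potentially semi-stable (resp.\ potentially crystalline) quotient of $S$ of type $(\w,\tau,\psi)$, see \cite{Kis}. The same data determine a representation
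\[V=\sigma(\tau)\otimes\Sym^{b-a-1}L^2\otimes{\det}^a\]
of $K=\GL_2(\Zp)$, with $\sigma^{\rm cr}(\tau)$ in place of $\sigma(\tau)$ in the potentially crystalline case. To a $K$-stable lattice $\Theta\subset V$, Pa\v{s}k\=unas \cite{Pas15} attaches a faithful Cohen--Macaulay $R$-module $M(\Theta)$. It is the local counterpart of a Taylor--Wiles--Kisin patched module.

Hu and Pa\v{s}k\=unas \cite[Question 7.1]{HP} ask whether $\Theta$ can be chosen so that $M(\Theta)$ is cyclic, that is, whether mod $p$ multiplicity one can be achieved in arbitrary weight and level. They prove this for crystalline types with $b-a\le 2p$. It is also known for generic tame types, by Emerton--Gee--Savitt \cite{EGS} in weight two and by Chan \cite{Chan} in weights small compared with $p$; these two papers allow unramified extensions of $\Qp$. All these proofs analyse the submodules of $\Theta/\varpi$. In general each Serre weight occurs in $\Theta/\varpi$ with unbounded multiplicity, and we will not analyse $\Theta/\varpi$ at all.

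Call the type \emph{even} if the weight $b-a+1$ is even and $\det\tau(-1)=1$. The type at $p$ of any newform with trivial character is even, whatever its weight and level. If $\tau$ is irreducible, it extends to two Weil--Deligne representations with the required determinant. They cut out two quotients $R^{\pm}$ of $R$, and correspond to two representations $V^{\pm}$ of the normaliser of an Iwahori subgroup, see \S\ref{types}. We treat these two halves separately.

\begin{thm}\label{main}
Let $(\w,\tau,\psi)$ be an even type and let $L$ be large enough. If $\tau$ is reducible, then $V$ contains a $K$-stable lattice $\Theta$ with $M(\Theta)\cong R$. If $\tau$ is irreducible, then $V^{\pm}$ contains a stable lattice $\Theta$ with $M(\Theta)\cong R^{\pm}$. The lattice does not depend on $\rho$.
\end{thm}

The first case includes the crystalline, semi-stable, crystabelline and unramified supercuspidal types. In the crystalline case of weight $2m+2$ the lattice is spanned by the $m$-th powers of those quadratic forms in $\Zp[X,Y]$ which are irreducible modulo $p$.

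\begin{rem}
The rings in Theorem \ref{main} are in particular Cohen--Macaulay. For crystabelline types with distinct characters, even or not, this property is the main theorem of \cite{HP}. Bao \cite{Bao} proves it for crystalline rings of weight less than $p$ times the Serre weight. Following Emerton, Bao also shows that patched \emph{coherent} cohomology is free of rank one in all weights, but over the ring $R[a_p]$ obtained by adjoining the trace of Frobenius.
\end{rem}

Without a parity condition the answer to the question is negative.

\begin{thm}\label{odd}
\begin{enumerate}
\item[(i)] For every type, and $L$ large enough, there is a lattice $\Theta\subset V$ such that $M(\Theta)$ is generated by two elements.
\item[(ii)] Suppose that $\rho$ is reducible and $\delta_1\delta_2^{-1}$ is unramified. If $\dim V$ exceeds a bound depending only on $\rho$, then $M(\Theta)$ needs at least two generators for every lattice $\Theta\subset V$. This remains so over every finite extension of $L$.
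\end{enumerate}
\end{thm}

Part (ii) applies, for instance, to crystalline lifts of large weight, which is then necessarily odd. For the remaining types which are not even, we do not decide whether the minimal number of generators is one or two.

The positive results come from a structure theorem. Let $N$ be the compact $S$-module with an action of $\GL_2(\Qp)$ which realises the $p$-adic local Langlands correspondence over $S$. Let $H$ be the normaliser of a non-split torus and let $Z$ be the centre of $\GL_2(\Qp)$.

\begin{thm}\label{free}
If $\psi=1$, then $N$ is a free module of rank one over $S\br{H/Z}$. For general $\psi$ the same holds over the group algebra twisted by the central character.
\end{thm}

So $M(\Theta)$ is cyclic as soon as $\Theta$ is generated by an eigenvector of $H$. Evenness is used only to find such a vector: it gives an involution with non-zero trace on $V$. To prove Theorem \ref{free} we reduce modulo the maximal ideal of $S$. The reduction consists of two copies of the regular representation of the torus, and when $\psi(-1)=1$ the Weyl element acts on them with opposite signs.

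Toric test vectors go back to Gross and Prasad \cite{GP}. The restriction of mod $p$ representations of $\GL_2(\Qp)$ to tori was studied by Morra \cite{Mor}; we need the action of the normaliser, and give a direct argument. The splitting of a module of rank two into two signed lines is parallel to the decomposition of $H^1(\Qp,\cdot)$ found by Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, which we do not use.

\subsection{Global application}\label{intro-global}
Let $\bar r:G_{\Q}\to\GL_2(k)$ be continuous, of determinant $\omega$, and absolutely irreducible on $G_{\Q(\mu_p)}$. Assume that its prime-to-$p$ conductor $\cN$ is squarefree and that $\rho=\bar r|_{G_{\Qp}}$ satisfies \eqref{G}. Take $\psi=1$. Let $r^{\un}:G_\Q\to\GL_2(\cR)$ be universal among deformations of determinant $\epsilon$ which are unramified outside $\cN p$ and unipotent on inertia at the primes dividing $\cN$. No condition is imposed at $p$, and $\cR$ is an $S$-algebra.

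All Hecke algebras below are generated over $\OO$ by the $T_\ell$ with $\ell\nmid\cN p$; no operator at $p$ is adjoined. A subscript $\bar r$ denotes localisation at the maximal ideal attached to $\bar r$.

\begin{thm}\label{global}
\begin{enumerate}
\item[(i)] Let $\tau$ be reducible and let $\Theta$ be the lattice of Theorem \ref{main}. Then $H_1(\Gamma_0(\cN),\Theta)_{\bar r}$ is free of rank two over its Hecke algebra $\mathbb T$, and $\cR\otimes_SR\cong\mathbb T$. For irreducible $\tau$ the same holds for $R^\pm$, on the quotient of $Y_0(\cN p)$ by the Atkin--Lehner involution at $p$.
\item[(ii)] Let $A_n$ be the Jacobian of the modular curve whose level is $\Gamma_0(\cN)$ away from $p$ and the normaliser of a non-split Cartan subgroup modulo $p^n$. Whenever it is non-zero, $(T_pA_n\otimes\OO)_{\bar r}$ is free of rank two over its Hecke algebra, and this algebra is a complete intersection. Moreover
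\[\varprojlim_n\,(T_pA_n\otimes\OO)_{\bar r}\cong r^{\un}.\]
\end{enumerate}
\end{thm}

Part (ii) is an analogue of Hida's description of the tower $X_1(p^n)$. It needs no ordinary projector, and it produces the whole universal deformation.

\subsection{Organization}
We fix notation in \S\ref{notation} and recall the properties of $N$ and of types in \S\ref{prelim}. The two statements about representations of $H$ are in \S\ref{input}. In \S\ref{proofs} we deduce Theorems \ref{main}, \ref{odd}(i) and \ref{free}. In \S\ref{further} we construct complete intersection quotients of $S$ and prove Theorem \ref{odd}(ii). Theorem \ref{global} is proved in \S\ref{glob}.

\section{Notation}\label{notation}

Put $G=\GL_2(\Qp)$. Let $P$ be the upper triangular Borel subgroup, $I\subset K$ the standard Iwahori subgroup, and $K_n$ the kernel of reduction modulo $p^n$ in $K$. Let $\RR_0=KZ$ and let $\RR_1$ be the normaliser of $I$. Pontryagin duals are written $(\cdot)^\vee$, and $\mm$ is the maximal ideal of $S$. We enlarge $L$ when convenient.

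Characters of $G_{\Qp}$ are regarded as characters of $\Qp^\times=Z$. Representations of groups containing $Z$ have central character $\psi$, except for $N$ and for duals, where it is $\psi^{-1}$. Injective objects and $\Ext$ groups refer to smooth $k$-representations with central character $\psi$. We only consider types for which $Z\cap K$ acts on $V$ by $\psi$, since otherwise $R=0$. Then $V$ is a representation of $\RR_0$.

Let $E=\Qp(\sqrt D)$ be a quadratic field, with $D$ of valuation $0$ or $1$. We identify $E$ with $\Qp^2$ by the basis $(\sqrt D,1)$. Multiplication by $\sqrt D$ and Galois conjugation become the matrices
\[\sqrt D=\begin{pmatrix}0&1\\D&0\end{pmatrix},\qquad j=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.\]
Put $H=H_E=E^\times\rtimes\langle j\rangle$. It lies in $\RR_0$ if $E$ is unramified and in $\RR_1$ if $E$ is ramified. Let $\Gamma$ be the group of principal units of $E$ of norm one. As $p\geq5$ we have $\Gamma\cong\Zp$. The element $j$ acts on $\Gamma$ by inversion, and $H/Z\Gamma$ has order $2(p+1)$ or $4$, which is prime to $p$.

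\section{Preliminaries}\label{prelim}

\subsection{The module $N$}
The following facts are proved in \cite{Pas13,Pas15}; see also \cite[\S3]{HP}.
\begin{enumerate}
\item[(N1)] $S\cong\OO\br{x_1,x_2,x_3}$, and $N$ is a topologically free $S$-module with a commuting action of $G$.
\item[(N2)] Put $J=(N/\varpi N)^\vee$ and $\kappa=J[\mm]$. If $\rho$ is irreducible, then $\kappa$ is irreducible and supersingular. Otherwise there is a non-split sequence $0\to\pi_1\to\kappa\to\pi_2\to0$, where $\pi_i=\Ind_P^G\mu_i$, $\mu_1=\delta_1\otimes\delta_2\omega^{-1}$ and $\mu_2=\delta_2\otimes\delta_1\omega^{-1}$.
\item[(N3)] $N$ is projective among compact $\OO\br K$-modules with its central character. Some $x\in\mm$ acts injectively on $N$, with $N/xN$ projective in the same category and finitely generated over $\OO\br K$.
\end{enumerate}

Let $U\supset Z$ be a closed subgroup of $\RR_0$ or $\RR_1$, acting continuously on a finitely generated $\OO$-module $\Theta$. Let
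\[M_U(\Theta)=(N\otimes_\OO\Theta)_U\]
be the Hausdorff coinvariants. For an ideal $\fb\subset S$, duality gives
\begin{equation}\label{fibre}
M_U(\Theta)/(\varpi,\fb)M_U(\Theta)\cong\Hom_U(\Theta,J[\fb])^\vee .
\end{equation}
Suppose that $U$ is open. The index of $U\cap\RR_0$ in $U$ is at most $2$, so $N$ and $N/xN$ are projective for $U$. Hence $M_U$ is exact, and $M_U(\Theta)$ is finite free over $\OO\br x$ when $\Theta$ is $\OO$-free. For $U=\RR_0$ this is the module $M(\Theta)$ of the introduction, and by \cite[Thm.~3.2]{HP}
\begin{equation}\label{ann}
R=S/\Ann M(\Theta)\quad\text{for every $K$-stable lattice }\Theta\subset V.
\end{equation}

\subsection{Types}\label{types}
By \cite{Hen} and \cite[\S\S15, 19]{BH}, every $\tau$ falls into one of four cases.
\begin{enumerate}
\item[(a)] $\tau$ is scalar. Then $\sigma^{\rm cr}(\tau)$ has dimension $1$ and $\sigma(\tau)$ has dimension $p$.
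\item[(b)] $\tau$ is a non-scalar principal series type. Then $\sigma(\tau)$ is induced from a character of the group of matrices in $K$ which are upper triangular modulo $p^n$, for some $n\geq1$.
\item[(c)] $\tau$ is supercuspidal and $\sigma(\tau)$ is a twist of a cuspidal representation of $\GL_2(\Fp)$.
\item[(d)] $\tau$ corresponds to a supercuspidal representation $\cInd_{U}^G\lambda$ with $\dim\lambda\in\{1,p\}$. Here $U=F^\times U^1$, where $F$ is a quadratic field embedded as in \S\ref{notation} and $U^1$ is an open normal pro-$p$ subgroup of $U$. If $F$ is unramified, then $U\subset\RR_0$, $\tau$ is reducible and $\sigma(\tau)=\Ind_U^{\RR_0}\lambda$. If $F$ is ramified, then $U\subset\RR_1$, $\tau$ is irreducible, and $\sigma(\tau)=\Ind_I^K\Lambda^+$ with $\Lambda^+=\Ind_U^{\RR_1}\lambda$.
\end{enumerate}

In the last case let $\Lambda^-$ be the twist of $\Lambda^+$ by the non-trivial character of $\RR_1/IZ$. Put $W=\Sym^{b-a-1}L^2\otimes\det^a$ and $V^\pm=\Lambda^\pm\otimes W$. For $\RR_1$-stable lattices $\Theta^\pm\subset V^\pm$ we write $M(\Theta^\pm)=M_{\RR_1}(\Theta^\pm)$ and $R^\pm=S/\Ann M(\Theta^\pm)$.

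These are the rings of the introduction. Indeed, if $\Theta^-$ is the twist of $\Theta^+$, then $M(\Ind_I^K\Theta^+)=M(\Theta^+)\oplus M(\Theta^-)$. Let $y$ be a closed point of $R[1/p]$ and $\Pi_y$ the corresponding Banach representation. The fibre of $M(\Theta^\pm)$ at $y$ is dual to $\Hom_{\RR_1}(V^\pm,\Pi_y)$. The locally algebraic vectors of $\Pi_y$ are $\pi_y\otimes W$, where $\pi_y$ corresponds to the Weil--Deligne representation at $y$; see \cite{Col} and \cite[\S4]{Pas15}. So the fibre is non-zero exactly when $\pi_y\cong\cInd_{\RR_1}^G\Lambda^\pm$. The two supports are thus disjoint after inverting $p$, and \eqref{ann} gives $R[1/p]=R^+[1/p]\times R^-[1/p]$. Hence $R^\pm$ is the reduced $\OO$-flat quotient of $R$ on which $\pi_y\cong\cInd_{\RR_1}^G\Lambda^\pm$.

\section{Representation theoretic input}\label{input}

\subsection{Restriction to $H$}
Let $C=\Ind_Z^H\psi$, with coefficients in $k$. It is an injective representation of $H$. For $s=\pm1$, let $C_s$ be induced from the character of $Z\langle j\rangle$ which extends $\psi$ and sends $j$ to $s$. Then $C=C_1\oplus C_{-1}$. Conjugation by $\sqrt D$ sends $j$ to $-j$, so $C_s\cong C_{\psi(-1)s}$. Therefore
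\begin{equation}\label{signs}
C\cong C_s\oplus C_{-\psi(-1)s}\qquad(s=\pm1).
\end{equation}

\begin{prop}\label{regular}
The restriction to $H$ of each of the following is isomorphic to $C$: an absolutely irreducible supersingular representation $\pi$; the sum $\pi_1\oplus\pi_2$ in \textup{(N2)}; the representation $\kappa$.
\end{prop}

\begin{proof}
We have $G=PH$ and $P\cap H=Z\langle j\rangle$, so $\pi_i|_H\cong C_{\delta_i(-1)}$. Since $\delta_1\delta_2=\psi\omega$, we have $\delta_2(-1)=-\psi(-1)\delta_1(-1)$, and \eqref{signs} gives the claim for $\pi_1\oplus\pi_2$. As $\pi_1|_H$ is injective, the sequence in (N2) splits over $H$. It remains to treat $\pi$.

\emph{Step 1: the tree.} By \cite{BL,Bre} there is an exact sequence
\begin{equation}\label{present}
0\to\cI\xrightarrow{\,T\,}\cI\to\pi\to0,\qquad \cI=\cInd_{KZ}^G\sigma,
\end{equation}
where $\sigma$ is a twist of $\Sym^rk^2$ and $0\le r\le p-1$. Write $\cI=\bigoplus_v\sigma_v$, the sum running over the vertices of the Bruhat--Tits tree. The Hecke operator $T$ is a sum of maps $T_{v,v'}:\sigma_v\to\sigma_{v'}$ for adjacent $v,v'$. If $I_e$ is the pro-$p$ Iwahori subgroup of the edge joining them, then $T_{v,v'}$ is the projection onto the line $(\sigma_v)_{I_e}$ followed by an isomorphism onto the line $\sigma_{v'}^{I_e}$.

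Let $v_n$ be the class of the lattice $\OO_n=\Zp p^n\sqrt D+\Zp$. The $H$-orbits of vertices are the sets $X_n=Hv_n$, $n\ge0$. For $n\ge1$, a vertex of $X_n$ has one neighbour in $X_{n-1}$ and $p$ in $X_{n+1}$. A vertex of $X_0$ has at least $p$ neighbours in $X_1$, and any other neighbour is in $X_0$. Put $\cI_n=\bigoplus_{v\in X_n}\sigma_v$, and let
\[T^+:\cI_n\to\cI_{n+1},\qquad T^-:\cI_{n+1}\to\cI_n\qquad(n\geq 0)\]
be the components of $T$. They commute with $H$, and $T=T^++T^-$ on $\cI_n$ for $n\ge1$.

Regard $\sigma_v$ as the space of binary forms of degree $r$. Its $p+1$ projections are the evaluations at the points of $\mathbb P^1(\Fp)$, and its $p+1$ invariant lines are spanned by the $r$-th powers of the rational linear forms. Since $r<p$, any $p$ of the projections are jointly injective and any $p$ of the lines span. Thus \emph{$T^+$ is injective and $T^-$ is surjective}. Moreover
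\begin{equation}\label{zero}
T^-T^+=0\quad\text{on }\cI_n\text{ for }n\ge1.
\end{equation}
Indeed, if $r>0$ then the invariants of $I_e$ die in the coinvariants, so $T_{v',v}T_{v,v'}=0$. If $r=0$ this composite is a scalar independent of $v'$, and it is summed over $p$ vertices.

\emph{Step 2: cohomology of one orbit.} Put $A_n=H^0(\Gamma,\cI_n)$ and $B_n=H^1(\Gamma,\cI_n)$. These are finite dimensional semisimple representations of $H/\Gamma$. Let $n\ge1$. The stabiliser of $v_n$ in $H$ is $Z\Gamma_n\langle j\rangle$, where $\Gamma_n\subset\Gamma$ is topologically generated by $\exp(p^n\sqrt D)$. In the basis $(p^n\sqrt D,1)$ of $\OO_n/p$, this generator acts by $\smatr1101$ and $j$ acts by $\smatr{-1}001$.

Hence $H^0(\Gamma_n,\sigma_{v_n})$ is the highest weight line, on which $j$ acts by a sign $s$ independent of $n$. On the coinvariants, which are given by the lowest weight line, $j$ acts by $\psi(-1)s$. Since $j$ inverts $\Gamma_n$, it acts on
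\[H^1(\Gamma_n,\sigma_{v_n})=\Hom(\Gamma_n,k)\otimes(\sigma_{v_n})_{\Gamma_n}\]
by $-\psi(-1)s$. Shapiro's lemma now gives
\begin{equation}\label{AB}
A_n\cong C_s^\Gamma,\qquad B_n\cong C_{-\psi(-1)s}^\Gamma\qquad(n\ge1).
\end{equation}

\emph{Step 3: cohomology of $\pi$.} The maps $T^+:A_n\to A_{n+1}$ are injective, so by \eqref{AB} they are bijective for $n\ge1$. It follows that $T$ is injective on $\bigoplus A_n$, with cokernel $(A_0\oplus A_1)/TA_0\cong A_1$.

Since $H^2(\Gamma,\cdot)=0$, the maps $T^-:B_{n+1}\to B_n$ are surjective, so they are bijective for $n\ge1$. By \eqref{zero}, $T^+$ vanishes on $B_n$ for $n\ge1$. Hence $T$ is surjective on $\bigoplus B_n$. Its kernel is that of the surjection $B_0\oplus B_1\oplus B_2\to B_0\oplus B_1$, which is isomorphic to $B_2$.

The long exact sequence of \eqref{present}, together with \eqref{signs} and \eqref{AB}, gives
\[H^1(\Gamma,\pi)=0,\qquad\pi^\Gamma\cong A_1\oplus B_2\cong C^\Gamma.\]
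As $C$ is injective, the last isomorphism extends to an $H$-map $\pi\to C$. Its kernel has no $\Gamma$-invariants, so it is zero. Its cokernel has no $\Gamma$-invariants because $H^1(\Gamma,\pi)=0$, so it is zero too.
\end{proof}

\subsection{Eigenvectors in types}
Let $(\RR,V')$ be $(\RR_0,V)$ if $\tau$ is reducible, and $(\RR_1,V^\pm)$ if $\tau$ is irreducible. In both cases $V'$ is an absolutely irreducible representation of $\RR$.

\begin{prop}\label{eigen}
Suppose that $\psi=1$. There is a quadratic field $E$ with $H_E\subset\RR$ such that $V'$ contains an eigenvector of $H_E$.
\end{prop}

\begin{proof}
It suffices to find $E$ and an element of $H_E\setminus E^\times$ with non-zero trace on $V'$. For such an element carries the generalised $\chi$-eigenspace of $E^\times$ to the generalised $\chi^{-1}$-eigenspace. So some $\chi$ with $\chi=\chi^{-1}$ occurs in $V'$, and $j$ has an eigenvector in the $\chi$-eigenspace.

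Since $\psi=1$, we have $\w=(-m,m+1)$ for some $m\geq0$. Every involution of $\PGL_2(\Qp)$ has trace $(-1)^m$ on $\Sym^{2m}L^2\otimes\det^{-m}$. So only the smooth factor of $V'$ matters.

We use the following remark. Let $U\subset\RR$ be open, and suppose that $U/Z$ is an extension of a finite cyclic group by a pro-$p$ group. Let $\lambda$ be a representation of $U/Z$ of odd dimension, and let $\iota\in U/Z$ be an involution. Then $\iota$ has non-zero trace on $\Ind_U^\RR\lambda$. Indeed, the Sylow $2$-subgroups of $U/Z$ are cyclic, so all its involutions are conjugate. The formula for an induced character then shows that the trace is a positive multiple of the odd integer $\tr\lambda(\iota)$.

In cases (a) and (b) take $E$ unramified and the element $j$. Its trace is odd in case (a), and non-zero by the remark in case (b).

In case (d) write $F=\Qp(\sqrt{D'})$; in case (c) use the same notation for the unramified quadratic field. The element $\iota=\smatr01{D'}0$ has non-zero trace. In case (d) this follows from the remark. In case (c) the twisting character is tame, because $\psi=1$. So $\sigma(\tau)$ is the cuspidal representation attached to a character $\theta$ of $\mathbb F_{p^2}^\times/\Fp^\times$, and the trace is $-\theta(\iota)-\theta(-\iota)=-2\theta(\iota)$.

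If $F$ is ramified, take $D=-D'$; then $\iota=\sqrt D\,j$ lies in $H_E\setminus E^\times$. If $F$ is unramified, take $E=F$ and a unit $u\in E$ of norm $D'$. The matrix $uj\in K$ has characteristic polynomial $X^2-D'$ and is not scalar modulo $p$. It is therefore $K$-conjugate to $\iota$, and has the same trace.
\end{proof}

\section{The main theorem}\label{proofs}

Let $\OO\br H_\psi$ be the $\OO$-dual, with the weak topology, of the module of continuous functions $f:H\to\OO$ satisfying $f(zh)=\psi(z)f(h)$ for $z\in Z$. For $\psi=1$ this is $\OO\br{H/Z}$. The following is the precise form of Theorem \ref{free}.

\begin{thm}\label{free2}
There is an $S$-linear $H$-equivariant isomorphism $N\cong S\wtimes_\OO\OO\br H_\psi$. In particular, if $\lambda$ is a representation of $H$ on a free $\OO$-module of rank $d$, then $M_H(\lambda)$ is free of rank $d$ over $S$.
\end{thm}

\begin{proof}
The module $\OO\br H_\psi$ is projective among compact representations of $H$ with central character $\psi^{-1}$, and its reduction modulo $\varpi$ is $C^\vee$. By Proposition \ref{regular}, $C^\vee\cong\kappa^\vee=N/\mm N$. Lift this isomorphism to a map $\OO\br H_\psi\to N$ and extend it $S$-linearly. By (N1) we obtain a map of topologically free $S$-modules which is bijective modulo $\mm$. It is therefore an isomorphism. The last assertion holds because $(\OO\br H_\psi\otimes\lambda)_H\cong\lambda$.
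\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\psi=\epsilon^{a+b-1}\psi_0$ with $\psi_0$ finitely ramified. The type is even, so $a+b-1$ is even and $\psi_0(-1)=1$. After enlarging $L$, the character $\psi$ is thus the square of a potentially crystalline character. Twisting by its inverse, we may assume that $\psi=1$.

Let $v\in V'$ be an eigenvector as in Proposition \ref{eigen}, with character $\chi$, and put $\Theta=\OO[\RR]v$. This is a lattice, since $\RR/Z$ is compact and $V'$ is irreducible. Its definition does not involve $\rho$. In $M_\RR(\Theta)$ we have $n\otimes gv=g^{-1}n\otimes v$ for $n\in N$ and $g\in\RR$. Hence the map
\begin{equation}\label{onto}
S\cong M_H(\chi)\longrightarrow M_\RR(\Theta),\qquad n\otimes1\mapsto n\otimes v,
\end{equation}
is onto. So $M_\RR(\Theta)\cong S/\Ann M_\RR(\Theta)$, and this ring is $R$ or $R^\pm$ by \eqref{ann} and \S\ref{types}.
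\end{proof}

In the crystalline case of weight $2m+2$ we may take for $v$ the $m$-th power of the norm form of the unramified quadratic field. This gives the lattice described in the introduction.

\begin{proof}[Proof of Theorem \ref{odd}(i)]
Take $E$ unramified and an eigenvector $v\in V$ of $E^\times$. Then $\lambda=\OO v+\OO jv$ is stable under $H$. If $\Theta=\OO[K]\lambda$, then $M(\Theta)$ is a quotient of $M_H(\lambda)$, which is free of rank at most two.
\end{proof}

Kisin's rings are defined by their points in characteristic zero. For even types we can now describe their torsion points. Keep the notation of \eqref{onto}. For an $S$-algebra $A$ of finite length put $\Pi_A=\Hom^{\rm cont}_S(N,A)$.

\begin{cor}
The $\chi$-eigenspace of $H$ in $\Pi_A$ is free of rank one over $A$. Let $v_A$ be a generator. Then $S\to A$ factors through $R$ (resp.\ $R^\pm$) if and only if $v\mapsto v_A$ extends to an $\RR$-equivariant map $\Theta\to\Pi_A$.
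\end{cor}

\begin{proof}
The restriction map $\Hom_\RR(\Theta,\Pi_A)\to\Hom_H(\chi,\Pi_A)$ is obtained by applying $\Hom_S(\cdot,A)$ to \eqref{onto}.
\end{proof}

\section{Further discussions}\label{further}

\subsection{Complete intersections}

\begin{prop}\label{ci}
Let $\psi=1$. Let $U\supset H$ be an open subgroup of $\RR_0$ or $\RR_1$, and let $\chi:U/Z\to\OO^\times$ be a smooth character. If $M_U(\chi)$ is non-zero, then it is isomorphic to $S/(f_1,f_2)$ for a regular sequence $f_1,f_2$.
\end{prop}

\begin{proof}
The module is a quotient of $M_H(\chi)\cong S$, and it is finite free over $\OO\br x$. So it has dimension $2$ and projective dimension $2$, and its minimal resolution has the form $0\to S^{d}\to S^{d+1}\to S$. We must show that $d\le1$.

Put $\bar U=U/Z$. Since $N$ is flat over $S$ and projective for $\bar U$,
\[d=\dim\Tor_2^S(k,M_U(\chi))=\dim H_2(\bar U,\kappa^\vee\otimes\chi)=\dim H^1(\bar U,\kappa^\vee\otimes\chi).\]
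The last equality is Poincar\'e duality: $\bar U$ has dimension $3$, it has no $p$-torsion, and its adjoint representation has trivial determinant.

By Proposition \ref{regular}, $\kappa^\vee$ is free over $k\br\Gamma$, so it has no non-zero vector fixed by an open subgroup. Inflation and restriction therefore embed $H^1(\bar U,\kappa^\vee\otimes\chi)$ into $(\mathsf S^1\kappa\otimes\chi)^H$. Here $\mathsf S^1\kappa=\varinjlim_{U'}H^1(U',\kappa^\vee)$, the limit being over open subgroups, is Kohlhaase's first smooth dual. By \cite[Prop.~5.4, Thm.~5.13]{Koh}, the functor $\mathsf S^1$ fixes a supersingular representation with trivial central character, and it exchanges $\pi_1$ and $\pi_2$. Proposition \ref{regular} now gives $\dim(\mathsf S^1\kappa\otimes\chi)^H\le\dim(C\otimes\chi)^H=1$.
\end{proof}

\subsection{Failure of cyclicity}
We first show that $R/\varpi$ approximates $S/\varpi$ when $V$ is large. For crystalline types this is proved by another method in \cite{Bao}. Note that $S/\varpi$ and $N/\varpi$ depend only on $\rho$.

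\begin{lem}\label{large}
Let $t\ge1$. If $\dim V$ exceeds a bound depending only on $\rho$ and $t$, then the kernel $\fa$ of $S\to R$ lies in $\mm^t+\varpi S$.
\end{lem}

\begin{proof}
Let $\Omega$ be the quotient of $k\br K$ on which $Z\cap K$ acts by $\psi^{-1}$. It is a crossed product of $\Omega_1=k\br{K_1/K_1\cap Z}$ with $\PGL_2(\Fp)$. Let $\fr\subset\Omega$ be generated by the maximal ideal of $\Omega_1$.

We claim that every non-zero two-sided ideal of $\Omega$ contains a power of $\fr$. Ardakov, Wei and Zhang \cite{AWZ} prove that the mod $p$ Iwasawa algebra of a principal congruence subgroup of $\SL_2(\Zp)$ has no prime ideals other than zero and the maximal ideal. So the claim holds for $\Omega_1$; one passes from $\Fp$ to $k$ by intersecting the Galois conjugates of an ideal. Inner automorphisms of the skew field $Q$ of fractions of $\Omega_1$ act trivially on its graded ring, which is commutative, whereas $\PGL_2(\Fp)$ acts on that ring faithfully. Thus $Q\otimes_{\Omega_1}\Omega$ is a crossed product by outer automorphisms, hence a simple ring. So every non-zero ideal of $\Omega$ meets $\Omega_1$ non-trivially, and the claim follows.

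Let $A_V$ be the image of $\OO\br K$ in $\End_L(V^*)$, and write $A_V/\varpi=\Omega/\fb_V$. This algebra has dimension $(\dim V)^2$. For each $i$ we have $\fb_V\subset\fr^i$ once $\dim V$ is large. If not, since the rings $\Omega/\fr^n$ are finite, there is a sequence of counterexamples with $\dim V\to\infty$ along which each $\fb_V+\fr^n$ is eventually constant. The constant values are $\fb+\fr^n$ for a two-sided ideal $\fb\not\subset\fr^i$. By the claim $\fb\supset\fr^n$ for some $n$. Then eventually $\fr^n\subset\fb_V+\fr^{n+1}$, so $\fr^n\subset\fb_V$ by Nakayama's lemma. This bounds $\dim V$, a contradiction.

Under right multiplication $A_V$ is a lattice in a sum of copies of $V$, so $\fa$ kills $A_V\otimes_{\OO\br K}N=M(A_V)$. For large $V$ it therefore kills $N/(\varpi,\fr^i)N$. The annihilators of these modules in $S/\varpi$ decrease with $i$ and have zero intersection, by (N1). By Chevalley's lemma they lie in the image of $\mm^t$ for large $i$.
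\end{proof}

Assume now that $\rho$ is reducible and $\delta_1\delta_2^{-1}$ is unramified. Then $\mu_1$ and $\mu_2$ agree on $P\cap K$, so $\pi_1|_K\cong\pi_2|_K$. The common $K$-socle $\sigma$ is a twist of $\Sym^{p-2}k^2$. By \cite{BL}, $\pi_i\cong\cI/(T-t_i)\cI$, where $\cI=\cInd_{KZ}^G\sigma$ and $t_1\neq t_2$ lie in $k^\times$. We recall two further facts.
\begin{enumerate}
\item[(E1)] $\dim\Ext^1_G(\pi_i,\pi_i)=2$, $\dim\Ext^1_G(\pi_1,\pi_2)=1$ and $\dim\Ext^1_K(\sigma,\pi_2)=2$. See \cite[Thm.~7.16, \S8]{BP}.
\item[(E2)] Let $B\cong k\br{y_1,y_2}$, with maximal ideal $\nn$, be the completed group algebra of the pro-$p$ completion of the diagonal torus of $G/Z$. Put $\tilde\pi_i=\Ind_P^G(\mu_i\otimes B^\vee)$. Let $J_i$ be the injective envelope of $\pi_i$ among locally finite representations, so that $J_1=J$. There are $S[G]$-linear exact sequences
\[0\to\tilde\pi_1\to J_1\to J_2,\qquad0\to\tilde\pi_2\to J_2\to J_1.\]
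The ring $S$ acts on each $\tilde\pi_i$ through a surjection onto $B$, and the composite $J_1\to J_2\to J_1$ is multiplication by some $c\in\mm$. See \cite[\S\S7--8]{Pas13}.
\end{enumerate}

\begin{prop}\label{notcyclic}
For such $\rho$, if $\Theta\subset V$ is a lattice with $\Ann M(\Theta)\subset\mm^4+\varpi S$, then $M(\Theta)$ is not cyclic.
\end{prop}

\begin{proof}
Suppose that it is cyclic, and write $h(X)=\dim_k\Hom_K(\Theta,X)$. By \eqref{fibre},
\begin{equation}\label{count}
h(J[\fb])=\dim_kS/(\varpi,\fb)\quad\text{for every ideal }\fb\supset\mm^4.
\end{equation}
In particular $h(\kappa)=1$. As $h(\pi_1)=h(\pi_2)$, both equal $1$. Let $f:\Theta\to\pi_1$ be non-zero. The map $M(f^{-1}(\sigma))\to M(\Theta)$ is injective by exactness, and surjective by \eqref{fibre} and Nakayama's lemma. So we may assume that $f(\Theta)=\sigma$.

Say that $f$ \emph{lifts} to an extension $0\to X\to\mathcal E\to\pi_i\to0$ if the map $\Theta\to\sigma\subset\pi_i$ lifts $K$-equivariantly to $\mathcal E$. Equivalently, the class of $\mathcal E$ dies under
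\[\Ext^1_G(\pi_i,X)\to\Ext^1_K(\sigma,X)\xrightarrow{f^*}\Ext^1_K(\Theta/\varpi,X).\]

\emph{Step 1: $f$ lifts to the non-split extension of $\pi_1$ by $\pi_2$.} By (N1) there is an exact sequence $0\to\kappa\to J[\mm^2]\to\kappa^{\oplus3}\to0$. By \eqref{count}, $h(J[\mm^2])=4$, so every $K$-map $\Theta\to\kappa^{\oplus3}$ lifts to $J[\mm^2]$. The socle of $J$ is $\pi_1$, so the connecting map $\Hom_G(\pi_1,\kappa^{\oplus3})\to\Ext^1_G(\pi_1,\kappa)$ is injective. We obtain a three-dimensional space of extensions to which $f$ lifts. By (E1), the kernel of $\Ext^1_G(\pi_1,\kappa)\to\Ext^1_G(\pi_1,\pi_2)$ has dimension at most two. So one of these extensions has non-zero image, and $f$ lifts to that image.

\emph{Step 2: $f$ lifts to every extension of $\pi_2$ by itself.} The $B[K]$-modules $\tilde\pi_1$ and $\tilde\pi_2$ are isomorphic. Thus the $B$-module $Q=\Hom_K(\Theta,\tilde\pi_i)^\vee$ is independent of $i$, and it is cyclic because $h(\pi_i)=1$. From (E2) we get an exact sequence
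\[0\to\tilde\pi_1[\nn^4]\to J[(c)+\mm^4]\to\tilde\pi_2[\nn^4].\]
With \eqref{count} this gives $2\dim Q/\nn^4Q\ge\dim S/(\varpi,c,\mm^4)\ge10$. If $\dim Q/\nn^2Q\leq2$, then $\dim Q/\nn^4Q\le4$, which is impossible. Hence $h(\tilde\pi_2[\nn^2])=3$.

So every $K$-map from $\Theta$ to the last term of
$0\to\pi_2\to\tilde\pi_2[\nn^2]\to\pi_2^{\oplus2}\to0$
lifts to the middle term. The socle of $\tilde\pi_2$ is $\pi_2$, so by (E1) the connecting map $\Hom_G(\pi_2,\pi_2^{\oplus2})\to\Ext^1_G(\pi_2,\pi_2)$ is bijective. This proves the assertion.

\emph{Step 3.} The operator $T$ acts on $X=\Ext^1_G(\cI,\pi_2)=\Ext^1_K(\sigma,\pi_2)$. It acts by $t_2$ on the line $\Hom_G(\cI,\pi_2)$. The presentation of $\pi_i$ gives an exact sequence
\[k\xrightarrow{t_2-t_i}k\to\Ext^1_G(\pi_i,\pi_2)\to X\xrightarrow{T-t_i}X.\]
By (E1), the image of $\Ext^1_G(\pi_i,\pi_2)$ is a line on which $T$ acts by $t_i$, and these two lines span $X$. Steps 1 and 2 show that $f^*$ vanishes on $X$. Since $\pi_1|_K\cong\pi_2|_K$, it also vanishes on $\Ext^1_K(\sigma,\pi_1)$. Hence $f$ lifts to $0\to\pi_1\to\kappa\to\pi_2\to0$. The lift does not land in $\pi_1$, so $h(\kappa)\ge2$. This is a contradiction.
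\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}(ii)]
Apply Lemma \ref{large} with $t=4$. The inclusion $\fa\subset\mm^4+\varpi S$ persists after a finite extension of $L$. Now use \eqref{ann} and Proposition \ref{notcyclic}.
\end{proof}

\section{Global applications}\label{glob}

We return to the setting of \S\ref{intro-global}. Let $U^p\subset\GL_2(\mathbb A^{\infty,p})$ be the level subgroup corresponding to $\Gamma_0(\cN)$. For an open subgroup $U\supset Z$ of $\RR_0$ or $\RR_1$, consider the orbifold
\[Y(U)=\PGL_2(\Q)\backslash\bigl((\mathbb C\setminus\mathbb R)\times\PGL_2(\mathbb A^\infty)\bigr)/U^pU\]
with its canonical model over $\Q$. Its stabilisers have order prime to $p$. Put $\widetilde H=\varprojlim_UH_1(Y(U),\OO)_{\bar r}$.

We use Emerton's local-global compatibility, in the form proved in \cite[\S7]{CEG}. There is an isomorphism
\begin{equation}\label{lgc}
\widetilde H\cong N\wtimes_Sr^{\un},
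\end{equation}
equivariant for $G\times G_\Q$, under which $T_\ell$ acts as $\tr r^{\un}(\mathrm{Frob}_\ell)$. In \cite{CEG} this is stated at tame level $\Gamma_1(\cN)$ and with variable determinant, for the dual Galois representation. One obtains \eqref{lgc} by taking coinvariants under the centre and using the comparison with $N$ in \cite[\S6]{CEG}. The hypotheses made there hold by \eqref{G} and because $\cN$ is squarefree.

\begin{prop}\label{control}
Let $\Theta$ be a representation of $U/Z$ on a finite free $\OO$-module, and suppose that $M_U(\Theta)\cong S/\fa$. Then
\[H_1(Y(U),\Theta)_{\bar r}\cong r^{\un}/\fa r^{\un}.\]
The ring $\cR/\fa\cR$ is finite free over $\OO$, and it is the Hecke algebra of this module.
\end{prop}

\begin{proof}
Homology in degree zero is Eisenstein, so it vanishes after localisation at $\bar r$. The Hochschild--Serre spectral sequence and \eqref{lgc} give
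\[H_1(Y(U),\Theta)_{\bar r}\cong(\widetilde H\otimes\Theta)_U\cong M_U(\Theta)\otimes_Sr^{\un}\cong r^{\un}/\fa r^{\un}.\]
The left side is finitely generated over $\OO$. It is torsion free, because $Y(U)$ is an open curve and so $H_2(Y(U),\Theta/\varpi)=0$. The right side is free of rank two over $\cR/\fa\cR$. Finally, $\cR$ is topologically generated by the traces of Frobenius elements, so its image in the endomorphisms of the module is the Hecke algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
For (i), apply Proposition \ref{control} with $U=\RR$ and the lattice of Theorem \ref{main}.

For (ii), take $E$ unramified and $U_n=HK_n$. The curve $Y(U_n)$ is the open part of the modular curve in the statement. The cusps contribute only Eisenstein classes, so
\[(T_pA_n\otimes\OO)_{\bar r}=H_1(Y(U_n),\OO)_{\bar r}.\]
By Proposition \ref{ci}, $M_{U_n}(\OO)\cong S/\fa_n$ for an ideal $\fa_n$ with two generators. By Proposition \ref{control}, the Tate module is free of rank two over its Hecke algebra $\cR/\fa_n\cR$.

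The local deformation problems at $p$, at $\infty$ and at the primes dividing $\cN$ are formally smooth. So the standard presentation (see \cite[Prop.~8.2]{HP}) writes $\cR$ as a quotient of $\OO\br{X_1,\dots,X_{g+2}}$ by $g$ elements, for some $g$. Then $\cR/\fa_n\cR$ is a quotient of the same ring by $g+2$ elements, and it is finite over $\OO$. Hence it is a complete intersection if it is non-zero.

Finally $\bigcap_nU_n=H$, so Theorem \ref{free2} gives
\[\varprojlim_n\,(T_pA_n\otimes\OO)_{\bar r}\cong\varprojlim_n\widetilde H_{U_n}\cong M_H(\OO)\otimes_Sr^{\un}\cong r^{\un}.\qedhere\]
\end{proof}

\end{document}
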